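\documentclass[a4paper]{jpconf}
\usepackage{amsmath,amssymb}

\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{( #1,#2 )}
\newcommand{\nb}[1]{\|#1\|_{\partial}}
\newcommand{\nc}[1]{\|#1\|_{\mathcal C}}
\newcommand{\DB}{\mathsf{A}}
\newcommand{\Rt}{\mathcal{R}}
\newcommand{\Df}{\mathcal{D}}
\newcommand{\cl}{\mathsf{c}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}
\title{The hot black hole as the global maximum of the boundary entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been proposed that the boundary term of the gravitational action is a Boltzmann-type entropy which is largest when Einstein's equations hold. We prove a global form of this principle for a hot spherical cavity in Euclidean gravity. Consider all compact spin four-manifolds with non-negative scalar curvature whose boundary is a given product $S^1\times S^2$ with positive mean curvature. If the circle is short enough, the boundary action has exactly one maximum among them, the large Schwarzschild black hole. No symmetry and no closeness to a solution are assumed, and the topology is otherwise arbitrary. The loss of entropy is at least quadratic in the displacement of any smoothly smeared boundary density. As the circle shrinks, the maximum tends to the Bekenstein-Hawking entropy of the wall.
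\end{abstract}

\section{Introduction}

Since Bekenstein \cite{Bekenstein} and Hawking \cite{Hawking} assigned an entropy to horizons, there have been many attempts to read the field equations as an equilibrium condition, see e.g.\ \cite{Jacobson}. Mandrin \cite{Mandrin} interprets the boundary action as an entropy of layers, the ``m-entropy'', and argues that it is maximal on solutions and falls off quadratically around them. That argument uses the first variation only. It cannot tell a maximum from a saddle, nor compare distant geometries. The same question arises in black hole thermodynamics \cite{GH}. York \cite{York} found that the large black hole has the lowest action among the spherical saddle points of a hot cavity. Its dominance is supported by a symmetry-reduced action \cite{WY} and by perturbation theory \cite{GR,MS}.

On the geometric side, a maximiser of the total mean curvature under the constraint $R\ge0$ must be Ricci-flat if it exists, see \cite{MM}. Shi and Tam \cite{ST} proved that convex Euclidean regions are maximisers. Rigidity and a sharp inequality have recently been obtained for small spherical caps \cite{ZZ,MY}, which are conformally flat. A mass comparison with curved instantons is available under toric symmetry \cite{AKK}. For general boundaries, upper bounds were found in \cite{Baer,FHH} and sharpened by Chow \cite{Chow}. For $R\ge0$, Chow's bound is attained only in the presence of a parallel spinor, which the Schwarzschild metric does not have. For a hot cavity whose mean curvature is only known to be positive, it gives asymptotically at least twice York's value.

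We determine here the exact maximum for the hot cavity. After stating the result, we surround an arbitrary geometry by layers which smooth its boundary data. We then compare it with the horizon region by means of a twisted Dirac equation, and finally turn to the statistical interpretation.

\section{The boundary action of a thermal cavity}

We set $\hbar$ and the speed of light to one. For a compact Riemannian four-manifold $V$ whose boundary has outward mean curvature $H$, we define
\begin{equation}
S[V]=\frac1{8\pi G}\int_{\partial V}H\,dA .
\end{equation}
This is the Riemannian form of the m-entropy, normalised so that $-S$ is the Euclidean action when $R=0$. Without a bulk constraint there is no maximum, since $H$ can be raised at will by changing the metric in a thin collar. We impose $R\ge0$, which includes the scalar-flat metrics of the positive action conjecture \cite{GHP}. We also impose $H>0$, as is appropriate for a density which counts states.

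We call $V$ an \emph{admissible filling} of the cavity $(\beta,r)$ if it is smooth, compact, connected and spin, has $R\ge0$ and $H>0$, and its boundary is isometric to the product of a circle of length $\beta$ with a round sphere of radius $r$.

\medskip
\noindent\textbf{Theorem.} {\it There is $\varepsilon_*>0$ with the following property. Let $\beta<\varepsilon_*r$, and let $r_h\in(2r/3,r)$ solve $\beta=4\pi r_h\sqrt{1-r_h/r}$. Then every admissible filling satisfies
\begin{equation}\label{main}
S[V]\le S_{\max}=\frac{\pi r_h(4r-3r_h)}{G},
\end{equation}
with equality if and only if $V$ is isometric to the region between the horizon and radius $r$ in the Euclidean Schwarzschild space of horizon radius $r_h$. If $H_0$ is the boundary mean curvature of that region, there is $c(\beta,r)>0$ such that, whenever $\|f\|_{C^2(\partial V)}\le1$,
\begin{equation}\label{gauss}
S_{\max}-S[V]\ge\frac{c(\beta,r)}{G}\Big(\int_{\partial V}f\,(H-H_0)\,dA\Big)^2 .
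\end{equation}}

\noindent The statement is scale invariant. We choose the unit of length so that $r_h=l$, a large odd integer which will be fixed in section \ref{sec:max}. In terms of the distance $\rho$ from the horizon, the Schwarzschild metric is
\begin{equation}
g_0=d\rho^2+\gamma_\rho,\qquad \gamma_\rho=b^2d\theta^2+r^2d\Omega^2,\qquad r'=\sqrt{1-l/r},\qquad b=2lr',
\end{equation}
where $\theta$ has period $2\pi$. We write $B_\rho$ for the layer at distance $\rho$ and $X_\rho$ for the region which it encloses. The layer has mean curvature $H_0=b'/b+2r'/r$ and scalar curvature $\kappa=2/r^2=H_0'+H_0^2$, and
\begin{equation}
m(\rho)=\int_{B_\rho}H_0\,dA=8\pi^2l(4r-3l).
\end{equation}
This gives the value in (\ref{main}). For $\rho\le2$, the ratios $b/\rho$, $r/l$ and the product $\rho H_0$ are $1+O(\rho^2/l^2)$. The hot cavities are the layers $B_{\rho_0}$ with small $\rho_0$.

\section{The boundary action in terms of spinors}
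\label{sec:spin}

We shall use compact connected spin manifolds made of smooth pieces with $R\ge0$. The pieces are glued along isometric hypersurfaces (corners), across which the mean curvature does not increase in the outward direction. The metric is Lipschitz in Gaussian coordinates. The outer boundary has unit normal $\nu$ and $H>0$. We write $\|\cdot\|$ and $\nb{\cdot}$ for the $L^2$ norms in the bulk and on the outer boundary, $\ip{\cdot}{\cdot}$ for the real inner product and $\cl$ for Clifford multiplication.

Let $D$ be the Dirac operator, possibly twisted, so that $D^2=\nabla^*\nabla+R/4+\Rt$, where $\Rt$ is the twisting curvature term. With an orthonormal tangent frame $t_i$, the boundary operator is $\DB=\sum_i\cl(\nu)\cl(t_i)\nabla_{t_i}+H/2$. It is self-adjoint and depends only on the metric, spin structure and twisting connection of the boundary. It interchanges the ranges of the projections $\Pi_\pm=\frac12(1\pm{\rm i}\cl(\nu))$. Each corner contributes half the drop of the mean curvature times $|\psi|^2$ to the Lichnerowicz-Witten identity \cite{Witten,ST}, and therefore
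\begin{equation}\label{lich}
\|D\psi\|^2\ge\|\nabla\psi\|^2+\int\ip{\Rt\psi}{\psi}+\int_\partial\Big(\frac H2|\psi|^2-\ip{\DB\psi}{\psi}\Big).
\end{equation}
Suppose that, for all $\psi$,
\begin{equation}\label{coerc}
\Big|\int\ip{\Rt\psi}{\psi}\Big|\le\frac12\|\nabla\psi\|^2+\frac14\int_\partial H|\psi|^2 .
\end{equation}
Under either boundary condition $\Pi_\pm\psi=0$, the term with $\DB$ vanishes, so $D:W^{1,2}\to L^2$ is injective with closed range. The two conditions are adjoint to each other. By elliptic regularity, which holds for Lipschitz metrics \cite{BC}, the cokernel for one is the kernel for the other. Hence $D$ is invertible in both cases.

Given a boundary spinor $\varphi$, we can thus solve $D\Psi^\pm=0$ with $\Pi_\pm\Psi^\pm=\Pi_\pm\varphi$. Put $Z^\pm=\Pi_\mp(\Psi^\pm-2\DB\varphi/H)$. Completing the square in (\ref{lich}) and adding the two cases gives
\begin{equation}\label{HM}
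\sum_\pm\Big[\|\nabla\Psi^\pm\|^2+\int\ip{\Rt\Psi^\pm}{\Psi^\pm}+\int_\partial\frac H2|Z^\pm|^2\Big]\le\int_\partial\Big(\frac2H|\DB\varphi|^2-\frac H2|\varphi|^2\Big).
\end{equation}
Without twisting, the non-negativity of the right side is the inequality of Hijazi and Montiel \cite{HM}.

Let the boundary be $B_\rho$, without twisting. The lowest eigenvalue of $\DB^2$ is $\lambda^2=1/(4b^2)+1/r^2$ if spinors are antiperiodic around the circle, and $\lambda^2=1/r^2$ if they are periodic. Choose an orthonormal basis $\psi_i$ of this eigenspace consisting of eigenspinors of $\DB$. By homogeneity, $\sum_i|\psi_i|^2$ is constant. For real $f$ we have $|\DB(f\psi_i)|^2=(|\nabla f|^2+\lambda^2f^2)|\psi_i|^2$. Summing (\ref{HM}) over $\varphi=f\psi_i$, we obtain
\begin{equation}\label{hardyB}
\int_{B_\rho}Hf^2\le4\int_{B_\rho}\frac{|\nabla f|^2+\lambda^2f^2}{H}.
\end{equation}

\section{Transport of the boundary action through multiple layers}
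\label{sec:layers}

Following Bartnik \cite{Bartnik} and Shi and Tam \cite{ST}, see also \cite{EMW}, we attach to a filling of $B_{\rho_0}$ layers with metric $g=N^2d\rho^2+\gamma_\rho$. Their mean curvature is $H=wH_0$, where $w=1/N$. The metric is scalar-flat if and only if
\begin{equation}\label{flow}
H_0\,\partial_\rho N=N^2\Delta N+\frac\kappa2(N-N^3),
\end{equation}
where $\Delta$ is the Laplacian of the layer. By the maximum principle, $N$ stays in any interval which contains $1$ and its initial values. Smooth positive data therefore give a solution up to $\rho=1$. Since $\kappa/H_0=m'/m$, comparison with solutions depending only on $\rho$ shows that every solution starting at $\rho_a$ obeys
\begin{equation}\label{barrier}
w^2\ge1-m(\rho_a)/m(\rho).
\end{equation}

Let $\av{\cdot}$ be the average over a layer and put $F=(w-1)^2/w=(N-1)^2/N$. Equation (\ref{flow}) reads $H_0\partial_\rho w=-\Delta N-\frac\kappa2(w-N)$. For $f$ independent of $\rho$, this gives
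\begin{equation}\label{moment}
\frac d{d\rho}\int_{B_\rho}f\,(H-H_0)=\int_{B_\rho}\Big(\frac\kappa2fF-(N-1)\Delta f\Big).
\end{equation}
In particular, the excess $M(\rho)=\int_{B_\rho}(H-H_0)$ grows between $\rho_a$ and $\rho_b$ by
\begin{equation}
Q(\rho_a,\rho_b)=8\pi^2\int_{\rho_a}^{\rho_b}b\,\av F\,d\rho\ge0 .
\end{equation}

For an admissible filling with boundary mean curvature $H_V$, let $\Df=\int(H_0-H_V)$ be its deficit. We start (\ref{flow}) from
\begin{equation}
w=\alpha H_V/H_0,\qquad \alpha=\min\Big(1,\ \int H_0\Big/\int H_V\Big).
\end{equation}
The corner then has the right sign, $\av w\le1$ initially, and $M(\rho_0)=-\max(\Df,0)$. Put $Q^0=Q(\rho_0,2\rho_0)$. We shall prove that, for all sufficiently small $\rho_0$,
\begin{equation}\label{claim}
\Df\le Q^0/4\quad\Longrightarrow\quad V\ \mbox{is isometric to}\ X_{\rho_0}.
\end{equation}
This implies (\ref{main}) with its equality case. Suppose from now on that (\ref{claim}) fails for a sequence of fillings $V_j$ of $B_{\rho_j}$ with $\rho_j\to0$. Their mean curvatures may be very concentrated. The next lemma removes this difficulty at the price of a fraction of $Q$.

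\medskip
\noindent\textbf{Lemma 1.} {\it Along a subsequence, $V_j$ can be extended up to $\rho=1$ by solutions of (\ref{flow}), with one further corner at a radius tending to zero, so that the following holds.
\begin{enumerate}
\item $N_j\to1$ smoothly on compact subsets of $0<\rho\le1$.
\item For fixed $\delta\in(0,1]$ and large $j$, we have $M_j(\delta)\ge Q_j/2$, where $Q_j=Q(\rho_j,\delta)$.
\item For large $j$, spinors on the layers are antiperiodic, as they are in $X_1$.
\end{enumerate}}

\noindent\emph{Proof.} Constants may depend on $l$ here. Consider first the solution without a further corner. If $\Phi$ is convex with a minimum at $1$, then $(w-N)\Phi'(w)\ge0$, so
\begin{equation}\label{convex}
H_0\frac d{d\rho}\av{\Phi(w)}\le-\av{\Phi''(w)\,w^{-2}|\nabla w|^2}.
\end{equation}
Thus $\av F$, $\av{(w-1)_+}$ and $\av{|w-1|}$ do not increase, and $\av w\le2$. Since $F\le w+N$, (\ref{barrier}) gives $Q^0_j\le C\rho_j$. Hence $M_j(\rho_j)\to0$.

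Inequality (\ref{hardyB}) holds on every layer, and $4\lambda^2/H_0^2\le\mu$ for a function $\mu=1+O(\rho^2/l^2)$ with $1\le\mu\le2$. Applying it to a function $f(w)$ with $f'^2\le\Phi''/w$ turns (\ref{convex}) into
\begin{equation}\label{diss}
\frac d{d\rho}\av{\Phi(w)}\le-\frac{H_0}4\av{(w-\mu N)f(w)^2}.
\end{equation}

Take first $\Phi=(w-1)_+^2/w$ and $f=(1-1/w)_+$. Then $(w-\mu N)f^2\ge wf^3-C\rho^2$, and H\"older's inequality gives $\av{(w-1)_+}^3=\av{wf}^3\le4\av{wf^3}$. Initially $\av\Phi\le1$. Integrating (\ref{diss}) and using monotonicity, we find
\[
\av{(w-1)_+}^3(\rho)\le C/\ln(\rho/\rho_j).
\]
Also $\av{w-1}=M/m\ge-o(1)$. Therefore $\av{|w_j-1|}\to0$ uniformly on $[s,1]$ for each fixed $s>0$.

Next fix a small $s$, let $\Lambda>2$ and take $f=\big(\ln(\min(w,\Lambda)/2)\big)_+$. Let $\Phi\in C^1$ vanish for $w\le2$, with $\Phi''=1/w$ on $(2,\Lambda)$ and $\Phi''=0$ beyond. Then $\Phi\le\ln(\Lambda/2)F$, and $w-\mu N\ge w/2$ where $f\ne0$. Integration of (\ref{diss}) over $[2s,3s]$ yields a radius $s_j$ in this interval with
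\begin{equation}
\av{w\,1_{w\ge\Lambda}}(s_j)\le\frac{C\av F(2s)}{\ln(\Lambda/2)}\le\frac{C\,Q(s,2s)}{s^2\ln(\Lambda/2)} .
\end{equation}
Choose $\Lambda$, depending on $s$ but not on $j$, so that the right side is at most $Q(s,2s)/(4m(1))$.

At $s_j$ we replace $w$ by a smooth function of $w$ which equals $w$ for $w\le\Lambda$ and otherwise lies between $\Lambda$ and $\min(w,2\Lambda)$. We then restart (\ref{flow}). This corner lowers $H$, does not increase $\av{|w-1|}$, and lowers $M$ by at most $Q(s,2s)/4$. For $\delta>3s$ and large $j$ we therefore have $M_j(\delta)\ge-Q_j/4+Q_j-Q_j/4$.

On $[4s,1]$, the new $w$ is at most $2\Lambda$ and is bounded below by (\ref{barrier}). So (\ref{flow}) is uniformly parabolic there, and the Krylov-Safonov and Schauder estimates \cite{Lieberman} bound all derivatives on $[5s,1]$ independently of $j$. Convergence in the mean thus becomes smooth convergence. A diagonal sequence with $s\to0$ gives (i) and (ii).

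Finally, for periodic spinors, (i) and (\ref{hardyB}) with $f=1$ would give $H_0\le2/r$ at $\rho=1$. This is false for large $l$. \hfill$\square$

\section{Comparison with the horizon geometry}
\label{sec:compare}

Let $\hat V$ be $V_j$ together with its layers up to a small radius $\delta$. All statements below are for large $j$, with a threshold which may depend on every other parameter. In this section, \emph{the constants do not depend on $l$, $\delta$ or $j$}.

We would like to twist the Dirac operator with the spinor bundle of the model, as in Llarull's theorem \cite{Llarull}. However, there need not be any map $\hat V\to X_\delta$ extending the identity of the boundary, because the sphere may bound in $\hat V$. We therefore embed the model in a vector space by harmonic functions.

Let $L_l$ be the Legendre polynomial and let $Y:S^2\to\mathbb R^{2l+1}$ consist of spherical harmonics of degree $l$, with $Y(\Omega)\cdot Y(\Omega')=L_l(\Omega\cdot\Omega')$. Define $P=(P_x,P_y):X_2\to\mathbb R^{2l+3}$ by
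\begin{equation}
P_x=u_1(\rho)(\cos\theta,\sin\theta),\qquad P_y=L_l(2r/l-1)\,Y(\Omega).
\end{equation}
Here $u_1$ is the regular radial solution, with $u_1'(0)=1$, which makes $P_x$ harmonic. The radial equation for $P_y$ is Legendre's equation, so $P$ is harmonic for $g_0$. We claim that, for $o,o'\in X_1$,
\begin{equation}\label{embed}
|\nabla^kP|\le C_k,\qquad |P(o)-P(o')|\ge c\min\big(1,{\rm dist}(o,o')\big).
\end{equation}
The first bound follows from $1\le L_l(\cosh t)\le e^{lt}$ and interior estimates. As $l\to\infty$, $P_x$ tends smoothly to Cartesian coordinates on the disc. For the second bound it thus suffices to show $1-L_l(\cos t)\ge c\min(1,l^2t^2)$ on $[0,\pi]$. We use
\[
L_l(\cos t)=\sum_{k=0}^la_ka_{l-k}\cos((l-2k)t),\qquad a_k=4^{-k}\binom{2k}{k}.
\]
The coefficients sum to one and are at least $c/(l+1)$. This proves the claim termwise if $(l+1)t\le\pi$. It also gives $1-L_l(\cos t)\ge c\,[1-\sin((l+1)t)/((l+1)\sin t)]$. For the remaining $t$ the bracket is at least $1/2$, because $l$ is odd.

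We work in the slab of $\mathbb R^{2l+3}$ where the $x$-component has length at most $1/4$. By (\ref{embed}), there is a constant $c_0>0$ such that each point $p$ of the slab within $c_0$ of $P(X_1)$ has a unique nearest point $P(\pr(p))$, with $\pr(p)\in X_{1/2}$. Indeed, all candidates lie in a ball of radius $Cc_0$ in $X_1$, on which $|P-p|^2$ is uniformly convex. The implicit function theorem bounds the derivatives of $\pr$ in operator norm, independently of the dimension. Put $\tau=\min(c_0,{\rm dist}(\cdot,P(X_1)))$. Where $\tau<c_0$,
\begin{equation}\label{retr}
d\pr_p\circ dP_{\pr(p)}={\rm id}+O(\tau).
\end{equation}

Since $\mathbb R\oplus TS^2$ is the trivial bundle $\mathbb R^3$, the region $X_1$ has a global orthonormal frame $e_a$ with connection coefficients $O(1/l)$. It identifies the spinors of $X_1$ with $\mathbb C^4$, with constant Clifford matrices $\gamma_a$, connection form $\omega_0=O(1/l)$ and curvature $\mathcal F_{ab}=O(1/l^2)$. The vacuum equations say that
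\begin{equation}\label{ricci}
\sum_b\gamma_b\mathcal F_{ab}=0=\sum_b\mathcal F_{ab}\gamma_b .
\end{equation}
Let $\zeta(\tau)$ be a smooth cutoff, equal to $1$ for $\tau\le c_0/2$ and to $0$ near $c_0$. On the slab we define
\begin{equation}
\omega=\zeta\,\pr^*\omega_0,\qquad \Gamma=\zeta\sum_a\big((e_aP)\circ\pr\big)\,\gamma_a .
\end{equation}
The curvature of $\omega$ is $O(1/l)$. The vector of matrices $\Gamma$ and its derivative $\nabla\Gamma=d\Gamma+[\omega,\Gamma]$ are bounded.

Now let $p=(p_x,p_y)$ be the harmonic function on $\hat V$ with boundary value $P$. It lies in $W^{2,q}$ for all finite $q$. By the maximum principle, $|p|\le C$ and $|p_x|\le C\delta$, so $p$ takes values in the slab. As $j\to\infty$, $p\to P$ smoothly on compact subsets of $0<\rho\le\delta$. Indeed, by Lemma 1 any limit is bounded and harmonic away from the horizon. The horizon has codimension two and is therefore removable.

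We twist with $p^*\omega$. Thus our spinors $\Psi$ are linear maps from $\mathbb C^4$ to the spinor bundle of $\hat V$, with the norm normalised to $1$ on unitary maps. They satisfy $|\Rt\Psi|\le C|dp|^2|\Psi|/l$.

Since $|P|$ is constant on $B_\delta$, we can define
\begin{equation}
v=\delta^2+|P|^2_{B_\delta}-|p|^2,\qquad W=|dp|^2/v+|d\ln v|^2 .
\end{equation}
At each point, $v-\delta^2$ is the mean of $|P-p|^2$ over the boundary with respect to harmonic measure. Hence $\delta^2+\tau(p)^2\le v\le C$. On the boundary, $v=\delta^2$, and $|\partial_\nu v|\le C\delta$ because $p\to P$. Multiplying $-\Delta_gv=2|dp|^2$ by $f^2/v$ and integrating by parts gives the Hardy inequality
\begin{equation}\label{hardy}
\int Wf^2\le C\big(\|df\|^2+\delta^{-1}\nb f^2\big).
\end{equation}
As $|dp|^2\le CW$ and $H\ge c/\delta$, condition (\ref{coerc}) holds for large $l$.

It follows that every $W^{1,2}$ spinor, or vector of spinors, $\Xi$ satisfies
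\begin{equation}\label{dual}
|D\Xi|\le\sqrt W\,h\quad\Longrightarrow\quad\|\Xi\|^2\le C\big(\|h\|^2+\delta\nb\Xi^2\big).
\end{equation}
To see this, solve $D\chi=\Xi$ with $\Pi_+\chi=0$. By (\ref{lich}) and (\ref{hardy}), $\int W|\chi|^2+\delta^{-1}\nb\chi^2\le C\|\Xi\|^2$. Green's formula gives $\|\Xi\|^2\le\int|D\Xi||\chi|+\int_\partial|\Xi||\chi|$, and (\ref{dual}) follows from the Cauchy-Schwarz inequality.

The deviation from the model is measured by
\begin{equation}
E=\cl(dp)\Psi-\Psi\Gamma(p),\qquad \eta=|E|+\tau(p)|\Psi| .
\end{equation}
The flat version of $E$ appears in the rigidity argument of Mondal and Yau \cite{MY}, who also use a second Dirac equation to estimate errors.

\medskip
\noindent\textbf{Lemma 2.} {\it There are absolute constants $C_1,C_2$ such that, for large $l$ and small $\delta$, every solution of $D\Psi=0$ satisfies
\begin{equation}\label{key}
|\ip{\Rt\Psi}{\Psi}|\le\frac{C_1}l\,\eta^2,\qquad \|\eta\|^2\le C_2\big(\|\nabla\Psi\|^2+\delta\nb E^2\big).
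\end{equation}}

\noindent\emph{Proof.} From the definitions and $|dP_x|\ge c$, we have
\begin{equation}\label{point}
|dp||\Psi|\le|E|+C|\Psi|,\qquad |\Psi|\le C\big(|dp_x||\Psi|+\eta\big).
\end{equation}
Where $\tau\ge c_0/2$, it follows that $|dp||\Psi|\le C\eta$, which gives the first bound. Elsewhere put $U=\pr\circ p$ and $\Theta^a=\cl(U^*e^a)\Psi$. Then
\[
\ip{\Rt\Psi}{\Psi}=\frac12\sum_{a,b}\ip{\Theta^b\mathcal F_{ab}}{\Theta^a}.
\]
By (\ref{ricci}), this expression does not change if each $\Theta^a$ is replaced by $\Theta^a-\Psi\gamma_a$. The latter is $O(\eta)$ by (\ref{retr}). This proves the first bound.

Since $p$ and $\Psi$ are harmonic,
\begin{equation}
DE=-2\nabla_{\nabla p}\Psi-T,\qquad T=(\cl(dp)\Psi)\cdot\nabla\Gamma=E\cdot\nabla\Gamma+\Psi\,\Gamma\cdot\nabla\Gamma ,
\end{equation}
where the dot contracts the vector index with the derivative. Where $\tau<c_0/2$, (\ref{retr}) gives $\Gamma\cdot\nabla\Gamma=\sum\gamma_a\gamma_b\nabla^2_{ab}P+O(\tau)=O(\tau)$, because $P$ is harmonic. Elsewhere the bound $O(\tau)$ is trivial. Thus $|T|\le C\min(\eta,|dp||\Psi|)$. At points where $|dp|$ is below a small constant, (\ref{point}) gives $|\Psi|\le C\eta$. In all cases, therefore,
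\[
|DE|\le C|dp|\big(|\nabla\Psi|+\min(\eta,|\Psi|)\big).
\]
Write $J(t)=\int_{v\ge t}|\Psi|^2$. For any $v_1\in(0,1)$, (\ref{dual}) and $|dp|\le\sqrt{vW}$ yield
\begin{equation}\label{E1}
\|E\|^2\le C\big(\|\nabla\Psi\|^2+v_1\|\eta\|^2+J(v_1)+\delta\nb E^2\big).
\end{equation}

The gradient of $\tau$ is normal to $P(X_1)$ and so annihilates $\Gamma$. Hence $|d(\tau\circ p)||\Psi|\le|E|$ almost everywhere. The function $\tau|\Psi|$ vanishes on the boundary, and (\ref{hardy}) gives $\int W\tau^2|\Psi|^2\le C(\|E\|^2+\|\nabla\Psi\|^2)$. By (\ref{point}) and $\tau^2\le v$, we have $\tau^2|\Psi|^2\le Cv(W\tau^2|\Psi|^2+\eta^2)$. We use this on $\{v\le v_1\}$ and $\tau\le c_0$ on the rest, and find that $\|\tau\Psi\|^2$ is also bounded by the right side of (\ref{E1}). Fixing a small absolute $v_1$, we obtain
\begin{equation}\label{E2}
\|\eta\|^2\le C\big(\|\nabla\Psi\|^2+J(v_1)+\delta\nb E^2\big).
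\end{equation}

It remains to bound $J(v_1)$, which comes from points that communicate with distant parts of the wall. Put $\tilde v=v+C_0|p_x|^2$, so that $\Delta_g\tilde v=2C_0|dp_x|^2-2|dp|^2$. For a large absolute $C_0$, (\ref{point}) gives
\[
|\Psi|^2\Delta_g\tilde v\ge|\Psi|^2-C\eta^2 .
\]
Let $0<t<v_1/2$, and let $\delta$ be so small that $\tilde v\le t$ on the boundary. Let $\phi(\tilde v)$ be the continuous function which vanishes below $t$, has slope $1/t$ on $[t,2t]$ and has slope $1$ beyond. Then $\phi^2/\phi'\le C$ where $\tilde v>t$, and
\[
\int\phi|\Psi|^2\Delta_g\tilde v\le\int\big(2\phi|d\tilde v||\Psi||\nabla\Psi|-\phi'|d\tilde v|^2|\Psi|^2\big)\le C\|\nabla\Psi\|^2 .
\]
Since $\tilde v\ge v$, we get $J(2t)\le C(\|\eta\|^2+\|\nabla\Psi\|^2)$, with $C$ independent of $t$.

Finally, let $\vartheta(v)$ rise linearly in $\ln v$ from $0$ at $2t$ to $1$ at $v_1$. It vanishes on the boundary, and $D(\vartheta\Psi)=\cl(d\vartheta)\Psi$. So (\ref{dual}) gives $J(v_1)\le CJ(2t)/\ln^2(v_1/2t)$. For a small absolute $t$, the resulting term in $\|\eta\|^2$ is absorbed by the left side of (\ref{E2}). \hfill$\square$

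\section{The maximum of the boundary action}
\label{sec:max}

We now fix an odd $l\ge4C_1C_2$ which is large enough for the preceding sections. Constants may depend on $l$ from here on, but not on $\delta$ or $j$. We write $n=N-1$ and denote the average over $\theta$ by a bar.

By Lemma 1(iii), the bundle isometry which sends $\partial_\rho$ to $\partial_\rho/N$ and fixes vectors tangent to the layers lifts to spinors. It defines a unitary twisted spinor $I$ on the outer layers. On $B_\delta$ we have $p^*\omega=\omega_0$. Thus $\DB$ is the boundary operator of the model, in which $I$ is parallel. For a function $u$ independent of $\theta$, the definition of $\DB$ gives
\begin{align}
\DB(uI)&=\tfrac12H_0uI+\cl(\nu)\cl(du)I,\nonumber\\
\DB\big(\cl(\nu)\cl(du)I\big)&=-(\Delta u)I-\mu_0\,\cl(\nu)\cl(du)I,
\end{align}
with $\mu_0=H_0/2-r'/r=b'/(2b)>0$. We choose $u$ and $\varphi$ by
\begin{equation}\label{z}
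(\mu_0H_0-2\Delta)u=\bar H-H_0,\qquad z=\big(\mu_0u+\cl(\nu)\cl(du)\big)I,\qquad \varphi=I+z .
\end{equation}
Then $\DB\varphi=\bar HI/2$. The functions $\ip Iz=\mu_0u$ and $|z|^2=\mu_0^2u^2+|du|^2$ do not depend on $\theta$. Moreover, $\int H_0\ip Iz=M(\delta)$ and $\int(\bar H-H_0)\ip Iz\ge0$. The right side of (\ref{HM}) is therefore at most
\begin{equation}\label{rhs}
\frac12\int_\partial\frac{(H-\bar H)^2}H-M(\delta)-\frac12\int_\partial\bar H|z|^2 .
\end{equation}
Let $\Psi,Z$ be either of the pairs $\Psi^\pm,Z^\pm$. On the boundary, $|\Psi-I|\le|Z|+|z|+|\bar H/H-1|$. By (\ref{z}), this gives $\nb{\Psi-I}\le\nb Z+C\nb n$.

To use Lemma 2 we need the boundary value of $E$. For a small $\sigma$, consider the collar $\mathcal C=\{\sigma\delta\le\rho\le\delta\}$ and put
\begin{equation}
\xi=p-P,\qquad a^2=\nc n^2+\delta^2\nc{dn}^2+\delta\nb n^2,\qquad q=\delta\|\nabla\Psi\|+\delta^{1/2}\nb Z+a .
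\end{equation}
On $\mathcal C$, both $n$ and $\xi$ tend smoothly to zero as $j\to\infty$. Comparing with the model, we have
\begin{align}
E&=\cl(d\xi)I+O(|\xi|+|n|+|\Psi-I|),\nonumber\\
|\nabla_\rho I|&\le C(|dn|+|\xi|+|d\xi|),\qquad |\Delta_{g_0}\xi|\le C(|dn|+|n|/\rho).\label{collar}
\end{align}
Radial integration gives $\nc f\le C(\delta\nc{\partial_\rho f}+\delta^{1/2}\nb f)$, uniformly in $\sigma$. We apply this to $|\Psi-I|$ and to $\xi$, which vanishes on $B_\delta$. For small $\delta$, (\ref{collar}) then yields
\begin{equation}\label{c1}
\nc{d\xi}\le C(\|E\|+q),\qquad \delta^{1/2}\nb E\le C\big(\delta^{1/2}\nb{\partial_\rho\xi}+q\big).
\end{equation}

With $L=\ln(1/\sigma)$, we claim that
\begin{equation}\label{c2}
\delta^{1/2}\nb{\partial_\rho\xi}\le C\big(L^{-1/2}\nc{d\xi}+\delta\nc{\Delta_{g_0}\xi}\big),
\end{equation}
again with $C$ independent of $\sigma$. Call the left side $\Sigma$. Let $h$ be harmonic on $X_\delta$ with boundary value $\delta\,\partial_\rho\xi$. Since $|h|^2$ is subharmonic, $\av{|h|^2}\le C\Sigma^2$ on every layer. Let $\vartheta$ rise linearly in $\ln\rho$ from $0$ at $\sigma\delta$ to $1$ at $\sqrt\sigma\delta$. Green's formula gives
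\[
\Sigma^2=\int_\partial h\cdot\partial_\rho\xi=\int_{\mathcal C}\big(\vartheta\,h\cdot\Delta_{g_0}\xi+\vartheta'\,h\cdot\partial_\rho\xi-\vartheta'\,\xi\cdot\partial_\rho h\big).
\]
Here $\nc h\le C\delta\Sigma$ and $\nc{\vartheta'h}\le CL^{-1/2}\Sigma$. Radial integration gives $\av{|\xi|^2}\le CL\nc{d\xi}^2$, so that $\nc{\vartheta'\xi}\le C\nc{d\xi}$. Caccioppoli's inequality, with a logarithmic cutoff between $\sqrt\sigma\delta$ and $\delta$, gives $\int_{\rho\le\sqrt\sigma\delta}|dh|^2\le C\Sigma^2/L$. These bounds prove (\ref{c2}).

Together, (\ref{collar})--(\ref{c2}) give $\delta^{1/2}\nb E\le CL^{-1/2}\|\eta\|+Cq/\sigma$. We fix $\sigma$ so small that Lemma 2 yields
\begin{equation}\label{eta}
\|\eta\|^2\le2C_2\|\nabla\Psi\|^2+Cq^2,\qquad \int|\ip{\Rt\Psi}{\Psi}|\le\frac12\|\nabla\Psi\|^2+Cq^2 .
\end{equation}
Constants may now depend on $\sigma$ as well. We insert (\ref{rhs}) and (\ref{eta}) in (\ref{HM}). For small $\delta$, the terms $C\delta^2\|\nabla\Psi\|^2$ and $C\delta\nb Z^2$ are absorbed. With Lemma 1(ii), we arrive at
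\begin{equation}\label{final}
\frac14\sum_\pm\Big(\|\nabla\Psi^\pm\|^2+\int_\partial H|Z^\pm|^2\Big)+\frac{Q_j}2+\frac12\int_\partial\bar H|z|^2\le\frac12\int_\partial\frac{(H-\bar H)^2}H+Ca^2 .
\end{equation}
The right side involves only the outer layers, and $C$ does not depend on $\delta$.

Suppose that $Q_j>0$ along a subsequence. The functions $n_j/\sqrt{Q_j}$ solve the linear equations $H_0\partial_\rho f=N_j^2\Delta f-\frac\kappa2N_j(N_j+1)f$, whose coefficients converge smoothly. They are locally bounded in $L^2$ by the definition of $Q_j$. A subsequence therefore converges smoothly on compact subsets of $0<\rho\le\delta$ to a function $\hat n$ with
\begin{equation}\label{lin}
H_0\,\partial_\rho\hat n=(\Delta-\kappa)\hat n,\qquad 8\pi^2\int_0^\delta b\,\av{\hat n^2}\,d\rho\le1 .
\end{equation}
This equation separates. Since $1/(H_0b^2)=1/\rho+O(\rho)$, a non-zero mode depending on $\theta$ grows at least like $1/\rho$ as $\rho\to0$. The integral bound excludes this. So $\hat n$ does not depend on $\theta$, and the first term on the right of (\ref{final}) is $o(Q_j)$.

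We label the spherical harmonic components of $\hat n$ by $k>0$, where $k^2l^2/r^2$ is the eigenvalue of $\kappa-\Delta$. Let $y_k(\rho)$ be the mean square of such a component. For $\rho<\rho'\le\delta$, (\ref{lin}) gives
\begin{equation}\label{modes}
e^{k^2(\rho'^2-\rho^2)/2}\,y_k(\rho')\le y_k(\rho)\le e^{2k^2(\rho'^2-\rho^2)}\,y_k(\rho').
\end{equation}
We divide (\ref{final}) by $Q_j$, pass to the limit and evaluate $z$ from (\ref{z}). This gives
\begin{equation}\label{limit}
\frac12+c\sum_k\frac{y_k(\delta)}{1+\delta^2k^2}\le C\delta^2\sum_k(1+\delta^2k^2)^2\,y_k(\sigma\delta),
\end{equation}
with $c,C>0$ independent of $\delta$.

By (\ref{modes}), $\int_0^{\sigma\delta/2}b\,y_k\,d\rho\ge c\,\delta^2e^{3\sigma^2\delta^2k^2/8}y_k(\sigma\delta)$. In view of (\ref{lin}), there is a number $K$, independent of $\delta$, such that the modes with $\delta k\ge K$ contribute at most $1/4$ to the right side of (\ref{limit}). Each other mode contributes at most $C\delta^2(1+K^2)^2e^{2K^2}y_k(\delta)$. We now fix $\delta$ so small that this is at most $c\,y_k(\delta)/(1+K^2)$. Then (\ref{limit}) implies $1/2\le1/4$, a contradiction.

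Hence $Q_j=0$ for large $j$, and $N=1$ on all layers. Then $a=0$ and $z=0$, and (\ref{final}) gives $\nabla\Psi=0$ and $Z=0$. Thus $\Psi=I$ on the boundary and $|\Psi|=1$ everywhere. By (\ref{eta}), $\eta=0$.

Consequently, $p=P\circ U$ for a $C^1$ map $U:\hat V\to X_1$ with $\cl(U^*e^a)\Psi=\Psi\gamma_a$. The forms $U^*e^a$ are therefore orthonormal, and $U$ is a local isometry which is the identity on $B_\delta$. By the strong maximum principle for $|p_x|^2$, it maps the interior of $\hat V$ into the interior of $X_\delta$. It is thus a covering of $X_\delta$, with one sheet over the boundary, and hence an isometry. It preserves the distance from the boundary, so it maps $V_j$ onto $X_{\rho_j}$. This contradicts the choice of $V_j$. We have proved (\ref{claim}), and with it (\ref{main}) and the equality case.

\section{Statistical interpretation of the maximum}

It remains to prove (\ref{gauss}), which is trivial for the Schwarzschild region. For any other filling, (\ref{claim}) gives $Q^0<4\Df$. In particular $\alpha=1$, and the layers start with $H=H_V$. Both $|w-1|$ and $|N-1|$ are at most $\sqrt F+F$. We integrate (\ref{moment}) from $\rho_0$ to $\rho$ and average over $\rho\in[\rho_0,2\rho_0]$. For $\|f\|_{C^2}\le1$, this gives
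\begin{equation}
\Big|\int_{\partial V}f\,(H_V-H_0)\Big|\le C(\rho_0)\big(\sqrt{Q^0}+Q^0\big)\le C'(\rho_0)\sqrt\Df ,
\end{equation}
where we have used $\Df\le m(\rho_0)$. Since $\Df=8\pi G(S_{\max}-S[V])$, the theorem is proved.

If a geometry carries the weight $e^S$, as proposed in \cite{Mandrin}, then (\ref{gauss}) bounds its weight relative to the black hole by a Gaussian in each smeared density. In \cite{Mandrin} a Gaussian is obtained by expansion around an assumed maximum. The present bound holds for displacements of any size and across changes of topology.

The maximum also contains the horizon entropy. At fixed $r$, (\ref{main}) gives $\partial_\beta S_{\max}=r\sqrt{1-r_h/r}/G$, and we recover York's relations \cite{York} in the form
\begin{equation}
(1-\beta\,\partial_\beta)S_{\max}=\frac{4\pi r_h^2}{4G},\qquad S_{\max}=\frac{4\pi r^2}{4G}+\frac{\beta^2}{8\pi G}+O\Big(\frac{\beta^4}{Gr^2}\Big).
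\end{equation}
These now describe the supremum over all admissible geometries. In particular, the large black hole has strictly smaller Euclidean action than every other admissible scalar-flat filling, including every other admissible gravitational instanton.

\section{Conclusions}

For a sufficiently hot spherical cavity, maximising the boundary entropy over all admissible fillings selects the topology, the symmetry and the vacuum field equations at once. The unique maximiser is the large Schwarzschild black hole, and the entropy decreases at least quadratically in the smeared boundary densities.

The result concerns Riemannian spin manifolds, and it bounds the weight of each geometry without constructing a measure on them. The proof gives no numerical value for $\varepsilon_*$. Some restriction on the temperature is necessary: the flat filling $S^1\times B^3$ has $S=\beta r/G$, which exceeds the black hole value once $\beta>32\pi r/27$ \cite{York}. We do not know whether (\ref{main}) holds up to this transition, or without the spin assumption.

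\end{document}
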